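\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Incipient infinite clusters in 2D: localization and superlocalization of fractons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Laplacian and the adjacency operator of the incipient infinite cluster (IIC) on the triangular lattice, with no added potential. We prove that both operators almost surely have pure point spectrum, and that their eigenfunction correlators decay exponentially in the chemical distance. For the Laplacian, the localization length is at most a power of the inverse energy. The same results hold for the 2-arm and 4-arm IICs. On Kesten's IIC the correlator at Euclidean distance $n$ is $\exp(-n^{\beta+o(1)})$, where $\beta>1$ is the chemical distance exponent. This proves the localization of fractons predicted by Rammal and Toulouse (1983), and the superlocalization predicted by L\'evy and Souillard (1987), with the exponent suggested by Harris and Aharony.
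\end{abstract}

\section{Introduction}

Critical percolation in the plane has clusters of every size, but no infinite one. Kesten \cite{K1} produced an infinite graph with the geometry of the large critical clusters by conditioning the origin to have a long open arm. This graph is the incipient infinite cluster (IIC). Damron and Sapozhnikov \cite{DS} constructed versions with several arms. Yao \cite{Y} proved that the IICs with one, two and four arms have scaling limits on the triangular lattice, and found the winding variance in the 2-arm case.

Much of the physical interest in the IIC comes from its role as a medium for diffusion and for waves. Alexander and Orbach \cite{AO} called its vibrational modes \emph{fractons}. Rammal and Toulouse \cite{RT} predicted that fractons are localized at every frequency. L\'evy and Souillard \cite{LS} predicted that they are \emph{superlocalized}: they decay like $\exp(-|x|^a)$ with $a>1$. Harris and Aharony \cite{HA} argued that the natural variable is the chemical distance, that is, the graph distance in the cluster. This identifies $a$ with the chemical distance exponent for a typical cluster. Simulations have given conflicting values of $a$; see the review \cite{NYO}.

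Outside the spectrum, exponential decay of the resolvent in the graph distance is a general fact. Inside the spectrum it must come from interference, and to our knowledge even the spectral type of the IIC has been unknown. The closest rigorous results are the following.

\begin{itemize}
\item \emph{Diffusion on the IIC.} Kesten \cite{K2} proved that the random walk is subdiffusive. \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} recently obtained the scaling limits of the walk and of the chemical distance on critical clusters, and the existence of the corresponding exponents.
\item \emph{Quantum percolation.} Percolation clusters carry finitely supported eigenfunctions, which give the density of states a dense set of atoms \cite{CCFST}. For recent work on regular trees, see \cite{BO}.
\item \emph{The Anderson model.} For Bernoulli potentials, localization is known at all energies in one dimension \cite{CKM,SVW}, also without stationarity \cite{GK}. In higher dimensions it is known near the spectral edge \cite{DiS,LLZ}. Pure point spectrum at all energies on $\mathbb Z^2$ is proved in \cite{O} for uniformly distributed potentials.
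\end{itemize}

In this paper we prove both predictions. The disorder is discrete, the usual Wegner estimate is false because of the atoms, and unique continuation is false as well. We use instead the bottlenecks of critical clusters, which we obtain from multi-arm estimates.

Section \ref{s11} fixes the notation, and Section \ref{s12} states the results and outlines the proofs. Section \ref{s2} collects the tools. In Section \ref{s3} we cut critical clusters into small pieces along one-dimensional ``wires''. Section \ref{s4} deduces localization.

\subsection{The model and notation}\label{s11}

Let $\zeta=e^{i\pi/3}$, and let $\mathbb T$ be the triangular lattice with sites $\mathbb V=\mathbb Z+\zeta\mathbb Z$. Write $|x|$ for the graph distance from $0$ to $x$ in $\mathbb T$, and set
\[
D_r(x)=\{y:|y-x|\le r\},\qquad S_r(x)=\{y:|y-x|=r\}.
\]
For $r\ge1$, the hexagon $D_r(x)$ has at most $9r^2$ sites. Distances and diameters refer to $|\cdot|$ unless we say otherwise.

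Under $P$, the sites are independently blue (open) or yellow (closed) with probability $1/2$. Let $\mathcal A_1(r,R)$ be the event that a blue path joins $S_r(0)$ to $S_R(0)$. For $k=2,4$, let $\mathcal A_k(r,R)$ be the event that $k$ disjoint paths of alternating colors do so. The \emph{$k$-arm IIC measure} $\nu_k$ is the limit, as $R\to\infty$, of $P$ conditioned to have these arms from the origin to distance $R$ \cite{K1,DS}. Under $\nu_1$ the origin lies in an infinite blue cluster.

Let $G$ be the subgraph of $\mathbb T$ induced by the blue sites, and let $d$ be its graph distance. For $b\in\{0,1\}$, define on $\ell^2(G)$
\[
(H\psi)(x)=b\deg_G(x)\psi(x)-\sum_{y\in G,\ y\sim x}\psi(y).
\]
For $b=1$ this is the Laplacian, whose eigenfunctions are the fractons. For $b=0$ it is the Hamiltonian of quantum percolation. We use the energy window
\[
I=[E_0,12]\ \text{ with }0<E_0\le\tfrac12\quad(b=1),\qquad\quad I=[-6,6]\quad(b=0).
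\]
When $b=0$, the window contains the whole spectrum and we set $E_0=1/2$. The \emph{eigenfunction correlator} is
\[
Q(x,y)=\sup\big\{|\langle\delta_x,f(H)\delta_y\rangle|:\ f\text{ Borel},\ |f|\le 1_I\big\}\le1 .
\]
The letters $c,C$ denote positive absolute constants whose values may vary. In particular they do not depend on $E_0$.

\subsection{Main results}\label{s12}

\subsubsection{Localization in the chemical distance}

\begin{theorem}\label{t1}
There is an absolute constant $C_0$ with the following property. Fix $k\in\{1,2,4\}$, $b$ and $E_0$. Then $\nu_k$-almost surely there is $K<\infty$ such that, for all distinct $x,y$ in the same blue cluster,
\begin{equation}\label{main}
\tfrac12\,12^{-d(x,y)}\le Q(x,y)\le K\exp\Big\{\log^{C_0}(3+|x|)-E_0^{C_0}\,d(x,y)\Big\}.
\end{equation}
\end{theorem}

\begin{corollary}\label{c1}
Let $k\in\{1,2,4\}$. The following hold $\nu_k$-almost surely for every infinite blue cluster and every site $x$ in it.
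\begin{itemize}
\item The restriction of $H$ to the cluster has pure point spectrum. It has an orthonormal basis of eigenfunctions, each satisfying $|\psi(y)|\le C_\psi e^{-\gamma d(x,y)}$. Here $\gamma=2^{-C_0}$ if $b=0$, and $\gamma=(\min\{E,1\}/2)^{C_0}$ if $b=1$, where $E>0$ is the eigenvalue.
\item If $b=0$, then $\sup_{t\in\mathbb R}\sum_y e^{c\,d(x,y)}|\langle\delta_y,e^{-itH}\delta_x\rangle|^2<\infty$, the sum being over the cluster.
\end{itemize}
\end{corollary}

\subsubsection{Superlocalization}

By Corollary 1.3 of \cite{DMMY}, there is a constant $\beta$ such that $\nu_1$-almost surely
\begin{equation}\label{chem}
\min\{d(0,y):|y|\ge n\}=n^{\beta+o(1)}\quad\text{as }n\to\infty .
\end{equation}
It satisfies $1<\beta<4/3$ \cite{AB,DHS}, and numerically $\beta\approx1.13$. We use \eqref{chem} only for the next statement.

\begin{corollary}\label{c2}
Fix $b$ and $E_0$. Then $\nu_1$-almost surely
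\[
\sup_{|y|\ge n}Q(0,y)=\exp\big(-n^{\beta+o(1)}\big)\quad\text{as }n\to\infty .
\]
Moreover, each eigenfunction in the basis of Corollary \ref{c1} for the cluster of the origin satisfies $|\psi(y)|\le\exp(-|y|^{\beta-o(1)})$ as $|y|\to\infty$.
\end{corollary}

\begin{remark}
Sharpness is stated for the correlator because some eigenfunctions have finite support. Superlocalization is also lost on averaging, as observed in \cite{HA}. Indeed, by the FKG inequality a fixed geodesic of $\mathbb T$ from $0$ to $y$ is blue with $\nu_1$-probability at least $2^{-|y|-1}$. So the mean of $Q(0,y)$ is at least $24^{-|y|}/4$ for $y\ne0$.
\end{remark}

\begin{remark}
We do not obtain the optimal power of $E_0$ in \eqref{main}. Let $d_w$ be the exit time exponent of the random walk on the IIC, which exists by \cite{DMMY}. The fracton scaling of \cite{AO,RT} suggests the following.
\begin{conjecture}
For the Laplacian, the best rate of decay in \eqref{main} is $E_0^{\beta/d_w+o(1)}$ as $E_0\to0$.
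\end{conjecture}
\end{remark}

\subsubsection{Ideas of the proofs}

\emph{Geometry.} Since the six-arm exponent exceeds $2$, two large yellow clusters that come within one site of each other do so at polynomially many places. Many of these places carry a \emph{switch}, which is a short blue corridor with two optional pendant sites. The switches between two given yellow clusters lie in series and form a \emph{wire}. Removing the wires breaks $G$ into small pieces.

\emph{Localization.} We condition on everything except the pendant sites and proceed in three steps.
\begin{itemize}
\item At a fixed energy, both halves of a wire reflect waves almost perfectly. We cut each wire at a place where the two reflections are out of resonance. This gives a strict maximum principle for the values of a solution at the cuts.
\item Since $H$ has integer entries, these values control the solution everywhere, up to finitely supported eigenfunctions. This replaces the Wegner estimate and gives stretched exponential decay.
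\item A multiscale argument improves this to exponential decay in $d$. We then pass from one energy to all energies by counting intervals.
\end{itemize}

\section{Preliminary definitions and results}\label{s2}

\subsection{Arm estimates}

We use the RSW and BK inequalities freely. The following bounds concern disjoint monochromatic arms across an annulus with radii $1\le r<R$; see \cite{SW,N}.
\begin{enumerate}
\item One arm has probability at most $C(r/R)^c$.
\item For fixed $j\ge2$ and $\epsilon>0$, the probability of $j$ arms, not all of one color, is at most $C_{j,\epsilon}(r/R)^{(j^2-1)/12-\epsilon}$.
\item Three arms in a half-plane have probability at most $C(r/R)^2$.
\end{enumerate}
Suppose that up to $M$ exceptional sites may have the wrong color or be shared by arms. Then the polychromatic events satisfy
\begin{equation}\label{arms}
\begin{gathered}
P[\text{four arms}]+P[\text{three half-plane arms}]\le C_M(r/R)^{9/8},\\
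P[\text{six arms}]\le C_M(r/R)^{11/4}.
\end{gathered}
\end{equation}
To see this, divide the annulus into disjoint annuli of a large fixed ratio. All but $M$ of them are crossed by true arms, so independence and a union bound apply.

Quasi-multiplicativity and the polynomial lower bound for arm events \cite{N} show that $P[\mathcal A_k(2R,N)]$ is at most $CR^C$ times the probability of $k$ arms from the origin to distance $N$. Hence, by independence, every event $F$ determined by $D_R(0)$ satisfies
\begin{equation}\label{dom}
\nu_k[F]\le CR^C P[F].
\end{equation}

\subsection{Switches}

Define a path $p_{-3},\dots,p_3$ by $p_0=0$, with $p_{j+1}-p_j=\zeta$ for even $j$ and $p_{j+1}-p_j=\zeta^2$ for odd $j$. The sites of $5+5\zeta+10\mathbb V$ are called \emph{centers}. There is a \emph{switch} at a center $v$ if the sites $v+p_j$ are blue and all other sites of $D_3(v)$ are yellow, except that the two \emph{free sites} $v-1$ and $v+1+\zeta$ may have any color. In the picture, $\bullet$ is blue, $\circ$ is yellow and $\ast$ is free.
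\[
\begin{gathered}
{\circ}\quad{\circ}\quad{\bullet}\quad{\circ}\\[-3pt]
{\circ}\quad{\circ}\quad{\bullet}\quad{\circ}\quad{\circ}\\[-3pt]
{\circ}\quad{\circ}\quad{\circ}\quad{\bullet}\quad{\ast}\quad{\circ}\\[-3pt]
{\circ}\quad{\circ}\quad{\ast}\quad{\bullet}\quad{\circ}\quad{\circ}\quad{\circ}\\[-3pt]
{\circ}\quad{\circ}\quad{\circ}\quad{\bullet}\quad{\circ}\quad{\circ}\\[-3pt]
{\circ}\quad{\circ}\quad{\bullet}\quad{\circ}\quad{\circ}\\[-3pt]
{\circ}\quad{\circ}\quad{\bullet}\quad{\circ}
\end{gathered}
\]
The \emph{central edge} joins $v+p_0$ to $v+p_1$. A blue free site is a leaf of $G$ attached to an endpoint of this edge. The yellow sites of $D_3(v)$ form two connected sets, the \emph{banks}. Opposite corners of $D_3(v)$ lie in different banks.

The \emph{skeleton} $\Gamma$ is the blue graph obtained by coloring all free sites yellow. It determines the switches. Since the hexagons $D_3(v)$ are disjoint, the colors of the free sites are independent fair bits under $P^\Gamma:=P[\,\cdot\mid\Gamma]$.

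Let $\Gamma^+$ be the graph obtained by coloring all free sites blue. Its graph distance extends $d$, and we denote its closed balls by $B(x,r)$. These balls depend only on $\Gamma$, and $B(x,r)\subset D_r(x)$.

\subsection{Finitely supported eigenfunctions}

For a finite set $U$ of sites, we write $\ell^2(U)$ for $\ell^2(U\cap G)$. Let $\mathcal M(U)$ be the span of the eigenfunctions of $H$ supported in $U$. Their eigenvalues are algebraic, because $H$ has integer entries. The next lemma combines Kalman's observability criterion with an integrality argument of the kind used by L\"uck \cite{Lu}.

\begin{lemma}\label{kalman}
If $U$ has at most $s$ sites, $|E|\le12$, and $\varphi\in\ell^2(U)$ is orthogonal to $\mathcal M(U)$, then $\|\varphi\|\le e^{Cs^2}\|(H-E)\varphi\|$.
\end{lemma}

\begin{proof}
We may take $s$ to be a positive integer. Set $O\varphi=(1_{U^c}H^j\varphi)_{1\le j\le s}$. The spaces
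\[
V_j=\{\varphi:\ H^i\varphi\in\ell^2(U)\text{ for }0\le i\le j\}
\]
decrease, and $V_j$ is $H$-invariant as soon as $V_j=V_{j+1}$. Since $\dim V_0\le s$, we get $\ker O=V_s=\mathcal M(U)$.

The matrix $O^*O$ has integer entries and norm at most $C^s$. The product of its nonzero eigenvalues is a positive integer, so each of them is at least $e^{-Cs^2}$. Finally, $1_{U^c}H^j\varphi=1_{U^c}(H^j-E^j)\varphi$, which gives $\|O\varphi\|\le C^s\|(H-E)\varphi\|$.
\end{proof}

A \emph{reduced solution} in $B(x,r)$ at energy $E$ is a real $\psi\in\ell^2(B(x,r))$ that satisfies $H\psi=E\psi$ on $G\cap B(x,r-1)$ and is orthogonal to $\mathcal M(B(x,r-1))$. Its restriction to $B(y,r')$ is again a reduced solution if $d(x,y)+r'\le r$. For $x\in\Gamma^+$, let $q_{x,r}(E)$ be the least constant such that
\[
|\psi(x)|\le q_{x,r}(E)\,\|\psi\|\quad\text{for all reduced solutions }\psi,
\]
with $q_{x,r}=0$ if $x$ is yellow. Given $\Gamma$, this depends only on the free sites in $B(x,r)$.

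\begin{lemma}\label{qreg}
The function $q_{x,r}$ is $e^{Cr^4}$-Lipschitz on $I$. For each $t>0$, the set $\{E\in I:q_{x,r}(E)\ge t\}$ is a union of at most $Cr^2$ closed intervals.
\end{lemma}

\begin{proof}
Assume $x$ is blue. Put $\mathcal M=\mathcal M(B(x,r-1))$ and $\mathcal N=\ell^2(B(x,r-1))\ominus\mathcal M$. The reduced solutions form the orthogonal complement of $\mathcal M\oplus(H-E)\mathcal N$ in $\ell^2(B(x,r))$. If $h$ is the projection of $\delta_x$ onto $\mathcal M^\perp$, it follows that
\[
q_{x,r}(E)=\min_{\varphi\in\mathcal N}\|h-(H-E)\varphi\|.
\]
The minimizer has $\|(H-E)\varphi\|\le1$, so $\|\varphi\|\le e^{Cr^4}$ by Lemma \ref{kalman}. Using it at another energy gives the Lipschitz bound.

The same formula expresses $q_{x,r}^2$ as a ratio of two Gram determinants. These are polynomials in $E$ of degree at most $18r^2$, and the denominator has no zero in $I$ by Lemma \ref{kalman}.
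\end{proof}

\subsection{Products of random matrices}

Let $\angle(\cdot,\cdot)$ denote the \emph{sine} of the angle between two lines, or two nonzero vectors, in $\mathbb R^2$. It is a metric on the lines through $0$. For $w\in\mathbb R$, put
\[
N=\begin{pmatrix}1&w\\0&1\end{pmatrix},\qquad \bar N=\begin{pmatrix}1&0\\-w&1\end{pmatrix}.
\]
The use of a spectral gap in the next proof goes back to Shubin, Vakilian and Wolff \cite{SVW}; see also Goldsheid \cite{Go}.

\begin{lemma}\label{contract}
Let $0<w_0\le1$ and $|w|\ge w_0$. Let $g=B_mA_m\cdots B_1A_1B_0$, where the $B_j\in SL_2(\mathbb R)$ are arbitrary and deterministic, and $A_j=\bar N^{\xi_j'}N^{\xi_j}$ with independent fair bits $\xi_j,\xi_j'\in\{0,1\}$. Suppose that $\|g\|\le e^D$ always, where $D\ge1$. Then, with $\rho=1-cw_0^2$, all fixed nonzero $u,u'\in\mathbb R^2$ satisfy
\[
P[\angle(gu,gu')>\rho^m]\le15D\rho^{m/2}.
\]
\end{lemma}

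\begin{proof}
The operators $U_hf=f\circ h^{-1}$, for $h\in SL_2(\mathbb R)$, are unitary on $L^2(\mathbb R^2)$. We first show that
\begin{equation}\label{gap}
\big\|\tfrac14(1+U_{\bar N})(1+U_N)\big\|\le\rho .
\end{equation}
Suppose a unit vector $f$ has an image of norm $1-\epsilon$. Two applications of the parallelogram law show that $\|f-U_Nf\|$ and $\|f-U_{\bar N}f\|$ are at most $2\sqrt{8\epsilon}$.

Let $j=\lceil2/w_0\rceil$ and $X=\{|y_1|<|y_2|\}$. The sets $N^{-j}X$, $X$ and $N^jX$ are disjoint, so $f$ has norm at most $3^{-1/2}$ on one of them. Therefore $\|f1_X\|\le3^{-1/2}+2j\sqrt{8\epsilon}$. Using $\bar N$, we get the same bound for $\|f1_{X^c}\|$. One of these two norms is at least $2^{-1/2}$. Hence $\epsilon\ge cw_0^2$, which proves \eqref{gap}.

By \eqref{gap} and independence, any sets $X,X'$ of finite area satisfy
\begin{equation}\label{area}
\mathbb E\,|gX\cap X'|\le\rho^m|X|^{1/2}|X'|^{1/2}.
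\end{equation}
We may assume that $\det(u,u')=1$ and $\|u\|=\|u'\|$. If $\angle(gu,gu')>\rho^m$, then $\|gu\|\|gu'\|<\rho^{-m}$. Let $h_n\in SL_2(\mathbb R)$ have columns $e^nu$ and $e^{-n}u'$. The integer $n$ nearest to $\frac12\log(\|gu'\|/\|gu\|)$ then satisfies $|n|\le D+1$ and $\|gh_n\|\le3\rho^{-m/2}$.

For fixed $n$, this norm bound has probability at most $3\rho^{m/2}$. Indeed, apply \eqref{area} with $X$ the image of the unit disc under $h_n$ and $X'$ the disc of radius $3\rho^{-m/2}$. Summing over $n$ completes the proof.
\end{proof}

\section{Cutting the clusters along wires}\label{s3}

Let $L$ be a large multiple of $10$. Partition $\mathbb V$ into the \emph{tiles}
\[
\{a+a'\zeta:\ iL\le a<(i+1)L,\ jL\le a'<(j+1)L\},\qquad i,j\in\mathbb Z .
\]
Each tile is a rhombus. Its \emph{boundary} consists of the sites on its sides, and its other sites are \emph{interior}. Every switch lies in the interior of a tile.

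Let $\alpha>0$ be the absolute constant of Lemma \ref{pinch} below. A \emph{wire} is a connected set $W$ of vertices of $\Gamma$, interior to one tile, such that:
\begin{itemize}
\item[(W1)] exactly two edges of $\Gamma$ leave $W$;
\item[(W2)] $W$ meets a self-avoiding path of $\Gamma$ with both endpoints on the boundary of the tile;
\item[(W3)] $W$ contains the central edges of at least $L^\alpha$ switches, each of which is used by every path in $W$ between the two leaving edges.
\end{itemize}

\begin{lemma}\label{maximal}
Distinct maximal wires are disjoint and not adjacent.
\end{lemma}

\begin{proof}
Suppose that two wires $W,W'$ intersect or are adjacent, and that neither contains the other. They lie in the same tile. We show that $U=W\cup W'$ is a wire.

By connectedness, one leaving edge of $W$ has both endpoints in $U$, and so does one leaving edge of $W'$. By (W2), at least two edges leave $U$. These must be exactly the other leaving edge $f$ of $W$ and the other leaving edge $f'$ of $W'$, and $f\ne f'$. By (W1), $f'$ has no endpoint in $W$. So a path in $U$ from $f$ to $f'$ runs through $W$ from one leaving edge to the other, and $U$ inherits (W3).
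\end{proof}

A \emph{strip} is a row of three tiles. A \emph{crossing} of a strip is a blue path in it joining the two long sides.

\begin{lemma}\label{mincut}
For each $\eta>0$ there is $\epsilon>0$ such that, for large $L$, the following holds in a given strip with probability at least $1-\eta$. There is a self-avoiding path $\sigma$ between the short sides whose blue sites are at distance more than $\epsilon L$ from each other and from the tile boundaries. For each such blue site $x$, some crossing meets $\sigma$ exactly at $x$.
\end{lemma}

\begin{proof}
Take a largest family of disjoint crossings, and let $j$ be its size. By RSW and BK, there is $M=M(\eta)$ with $P[j>M]\le\eta/4$. By Menger's theorem, recoloring some $j$ sites destroys all crossings. Planar duality then gives a path $\sigma$ between the short sides with at most $j$ blue sites. It meets each of our $j$ crossings, so it has exactly one blue site on each. Call these sites defects, and assume $j\le M$.

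By the one-arm bound, we can choose $\epsilon_0$ such that, outside an event of probability $\eta/4$, no defect is within $\epsilon_0L$ of a tile corner.

Next, cover the sites within $\epsilon_1L$ of the tile sides, away from these corners, by $C/\epsilon_1$ balls of radius $2\epsilon_1L$. Suppose one of the balls contains a defect. Then $\sigma$ and the crossing through the defect give arms to distance $c\epsilon_0L$, with at most $M$ exceptional sites. There are three half-plane arms if the side lies on the boundary of the strip, and four polychromatic arms otherwise. By \eqref{arms} the total probability is at most $C_M\epsilon_1^{-1}(\epsilon_1/\epsilon_0)^{9/8}$. This is less than $\eta/4$ for small $\epsilon_1$.

Finally, two defects within $\epsilon L$ of each other give four blue and two yellow arms from scale $C\epsilon L$ to scale $c\epsilon_1L$. By \eqref{arms} this has probability at most $C_M\epsilon^{-2}(\epsilon/\epsilon_1)^{11/4}$, which is less than $\eta/4$ for small $\epsilon$.
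\end{proof}

Fix a tile $\Lambda$. An \emph{$\epsilon$-pair} consists of two distinct yellow clusters $Y,Y'$ of the configuration restricted to $\Lambda$, both of diameter at least $\epsilon L/2$. A \emph{pinch} of the pair is a blue site of $\Lambda$ adjacent to both clusters. A \emph{switch of the pair} is a switch with one bank in each cluster.

\begin{lemma}\label{pinch}
There is $\alpha>0$ such that, for each $\epsilon>0$, the following holds with probability tending to $1$ as $L\to\infty$. Every $\epsilon$-pair with a pinch $x$ at distance at least $\epsilon L$ from the boundary of $\Lambda$ has at least $L^{2\alpha}$ pinches in $D_{\epsilon L/10}(x)$.
\end{lemma}

\begin{proof}
For a large integer $\kappa>100$ and $i\ge1$, let
\[
A_i(z)=\{y:\ 8\kappa^i\le|y-z|\le\kappa^{i+1}/8\}.
\]
By \eqref{arms}, we can fix $\kappa$ so that six polychromatic arms cross $A_i(z)$ with probability at most $\kappa^{-5/2}$. Put $n=\lfloor\log_\kappa(\epsilon L/10)\rfloor$. The probability that, for some $z\in\Lambda$, such arms cross all but at most $n/10$ of $A_1(z),\dots,A_{n-1}(z)$ is at most
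\[
L^2\,2^n\,\kappa^{-\frac52(\frac9{10}n-1)}\longrightarrow0 .
\]
Assume that there is no such $z$, and fix a pair $Y,Y'$ and a pinch $x$ as in the statement.

Let $z\in D_{\kappa^n}(x)$ be a pinch and let $1\le i<n$. Both $Y$ and $Y'$ contain an arm across $A_i(z)$, and these arms divide the annulus into two sectors. Suppose $A_i(z)$ contains no pinch. Then every path in a sector from one arm to the other has at least two blue sites. By duality and Menger's theorem, each sector contains two disjoint blue arms, which makes six arms in all. Our assumption therefore gives:
\begin{equation}\label{scales}
\text{more than $n/10$ of the annuli $A_1(z),\dots,A_{n-1}(z)$ contain a pinch.}
\end{equation}

Set $z_n=x$, and define pinches $z_{n-1},\dots,z_1$ as follows. Say that step $i$ \emph{branches} if there is a pinch $z'$ with $4\kappa^i\le|z'-z_{i+1}|\le\kappa^{i+1}/4$. In that case the hexagons $D_{\kappa^i}(z')$ and $D_{\kappa^i}(z_{i+1})$ are disjoint subsets of $D_{\kappa^{i+1}}(z_{i+1})$, and we let $z_i$ be the center of one with the fewest pinches. Otherwise we let $z_i=z_{i+1}$.

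The hexagons $D_{\kappa^i}(z_i)$ are nested and contain $z_1$. So if step $i$ does not branch, then $A_i(z_1)$ contains no pinch. By \eqref{scales}, more than $n/10$ steps branch, and each of them at least halves the number of pinches. Hence $D_{\kappa^n}(x)$ contains at least $2^{n/10}$ pinches. We may take $\alpha=\log2/(30\log\kappa)$.
\end{proof}

We turn pinches into switches by a local modification, in the spirit of Aizenman and Grimmett \cite{AG}.

\begin{lemma}\label{surgery}
For each $\epsilon>0$, the following holds with probability tending to $1$ as $L\to\infty$. Every $\epsilon$-pair with at least $L^{2\alpha}$ pinches at distance at least $\epsilon L/2$ from the boundary of $\Lambda$ has at least $L^\alpha+2$ switches.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the event that the statement fails. For $\omega\in\mathcal B$, fix an offending pair $Y,Y'$. At least $cL^{2\alpha}$ centers $v$ lie within distance $10$ of one of the pinches in the statement. For each such $v$ we recolor $D_{20}(v)$. To describe this, translate $v$ to the origin.

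Choose a path in $Y$ from a neighbor of the pinch to distance $\epsilon L/4$, and let $y\in S_{20}$ be its last site in $D_{20}$. Define $y'\in Y'$ in the same way. The sites $y,y'$ are distinct and not adjacent.

A corner of $S_{20}$ has one neighbor in $S_{19}$, and every other site has two consecutive ones. Orient the shorter arc of $S_{20}$ from $y$ to $y'$. Let $y_1$ be the first neighbor of $y$ in $S_{19}$, and let $y_1'$ be the last neighbor of $y'$. The number of steps from $y_1$ to $y_1'$ along $S_{19}$ is the number of non-corner sites in the closed arc, which lies between $2$ and $61$. The cycle $S_{19}$ has length $114$. So a middle site $t$ between $y_1$ and $y_1'$, together with $-t$, separates $y_1$ from $y_1'$ in $S_{19}$. Choose a corner $19u\ne\pm t$ of $S_{19}$, and color as follows:
\begin{itemize}
\item $S_{20}$ is blue except for $y$ and $y'$;
\item $S_{19}$ is yellow except for $\pm t$;
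\item for $4\le j\le18$, $S_j$ is blue except for $\pm ju$;
\item $D_3$ carries a switch.
\end{itemize}
Call the result $\omega^v$. Its yellow sites in $D_{20}$ form two components. One contains $y$ and one bank, and the other contains $y'$ and the other bank. Outside $D_{20}$, the new clusters of $y$ and $y'$ are contained in $Y$ and $Y'$ respectively. They therefore form an $(\epsilon/5)$-pair with at most $L^\alpha+C$ switches, one of which is at $v$.

Let $X$ be the number of switches belonging to $(\epsilon/5)$-pairs with at most $L^\alpha+C$ switches. Then $X\le(L^\alpha+C)J^2$, where $J$ is the number of yellow clusters of $\Lambda$ with diameter at least $\epsilon L/10$. By RSW and BK, $\mathbb EJ^2\le C_\epsilon$. The map $(\omega,v)\mapsto(\omega^v,v)$ is at most $C$-to-one, and all colorings of $\Lambda$ are equally likely. Hence
\[
cL^{2\alpha}P[\mathcal B]\le C\,\mathbb EX\le C_\epsilon L^\alpha .\qedhere
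\]
\end{proof}

For large $r$, put $L=10\lfloor r^{1/20}/10\rfloor$, and let $Z$ be the union of the wires at this scale. A site $x$ is \emph{$r$-sparse} if every component of $\Gamma\setminus Z$ meeting $D_{2r}(x)$ has diameter at most $L^2$. This property depends only on the skeleton in $D_{3r}(x)$.

\begin{proposition}\label{sparse}
For large $r$ and every site $x$, we have $P[x\text{ is not $r$-sparse}]\le\exp(-r^{1/30})$.
\end{proposition}

\begin{proof}
We first show that, with probability tending to $1$, every crossing of a given strip meets $Z$. Assume the conclusions of Lemmas \ref{mincut}, \ref{pinch} and \ref{surgery}.

Let $z$ be a blue site of $\sigma$, and let $\Lambda$ be its tile. Follow the crossing through $z$ in both directions until it reaches the boundary of $\Lambda$, and call the resulting path $\gamma$. Since $\sigma$ meets the crossing only at $z$, it passes from one side of $\gamma$ to the other there. So the yellow clusters $Y,Y'$ in $\Lambda$ of the two neighbors of $z$ on $\sigma$ are separated by $\gamma$. They form an $\epsilon$-pair with pinch $z$, and hence have $j\ge L^\alpha+2$ switches.

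For each of these switches, the segment joining the two common neighbors of the endpoints of its central edge connects $Y$ to $Y'$. It meets $G$ only in that edge, so the edge lies on $\gamma$. Number these edges $e_1,\dots,e_j$ along $\gamma$.

For $i>1$, the segments across $e_1$ and $e_i$, together with paths in $Y$ and $Y'$, form a Jordan curve $\mathcal J_i$ in the rhombus. It meets $G$ only in $e_1$ and $e_i$. The endpoints of $\gamma$ are outside $\mathcal J_i$, so exactly the part of $\gamma$ between $e_1$ and $e_i$ is inside.

Let $W$ be the component of $\Gamma-\{e_1,e_j\}$ containing the part of $\gamma$ between $e_1$ and $e_j$. It lies inside $\mathcal J_j$, so it is interior to $\Lambda$ and satisfies (W1). The path $\gamma$ gives (W2). The curves $\mathcal J_2,\dots,\mathcal J_{j-1}$ give (W3). Thus $W$ is a wire.

Replace the passage of $\sigma$ through $z$ by a detour through $Y$, across $e_2$, and through $Y'$. Do this for each blue site of $\sigma$. The resulting curve joins the short sides and meets $G$ only in edges of wires. Every crossing meets this curve, which proves our claim.

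Call a tile \emph{blocked} if the claimed event holds in each of the four strips surrounding it. These events have finite range of dependence and probability tending to $1$. A path in $\Gamma\setminus Z$ that visits a blocked tile cannot leave the surrounding $3\times3$ block of tiles. So a component of diameter more than $L^2$ gives a chain of $cL$ distinct unblocked tiles, starting at any tile it meets. By a Peierls argument, such a chain starts in $D_{2r}(x)$ with probability at most $Cr^2e^{-cL}$.
\end{proof}

\section{Localization}\label{s4}

\subsection{Transfer matrices}

In this subsection $E\in I$ is transcendental. For an oriented edge $e=(u,u')$, write $\psi_e=(\psi(u'),\psi(u))$.

Let $U\subset G$ be finite and connected, with exactly two boundary edges $e=(u',u)$ and $f=(v,v')$, where $u,v\in U$. Put $H_U=1_UH1_U$ and $R=(H_U-E)^{-1}$. The entry $R_{uv}$ is a ratio of integer polynomials in $E$. The first nonzero coefficient of its expansion at infinity is, up to sign, the number of geodesics from $u$ to $v$ in $U$. Since $E$ is transcendental, $R_{uv}\ne0$.

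The equation $H\psi=E\psi$ on $U$ reads $\psi|_U=R(\psi(u')\delta_u+\psi(v')\delta_v)$. So any vector $\psi_e$ determines $\psi|_U$ and $\psi_f$, and
\begin{equation}\label{transfer}
\psi_f=g_U\psi_e,\qquad
g_U=\frac1{R_{uv}}\begin{pmatrix}1&-R_{uu}\\R_{vv}&R_{uv}^2-R_{uu}R_{vv}\end{pmatrix}\in SL_2(\mathbb R).
\end{equation}

Now consider an endpoint of the central edge of a switch. Let $\xi=1$ if its free site is blue, and $\xi=0$ otherwise. Eliminating the value of $\psi$ at the free site, we find that the transfer matrix across this endpoint is $T(2b-E+\xi w)$, where
\[
T(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix},\qquad w=b-\frac1{b-E}.
\]
Thus $w=1/E$ if $b=0$, and $w=E/(E-1)$ if $b=1$. In both cases $|w|\ge w_0:=E_0/4$. The transfer matrix across both endpoints, in either direction, has the form
\begin{equation}\label{switch}
T(2b-E+\xi'w)\,T(2b-E+\xi w)=T(2b-E)\,\bar N^{\xi'}N^{\xi}\,T(2b-E).
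\end{equation}

\subsection{A first decay estimate}

\begin{proposition}\label{first}
There are absolute constants $c_1,C_1>0$ such that, if $r\ge E_0^{-C_1}$ and $x\in\Gamma^+$ is $r$-sparse, then
\[
\sup_{E\in I}P^\Gamma\big[q_{x,r}(E)>e^{-\sqrt r}\big]\le\exp(-r^{c_1}).
\]
\end{proposition}

\begin{proof}
Since $E_0\le1/2$, we may assume that $r$ is large. Fix $\Gamma$, and consider the maximal wires that meet $D_{3r}(x)$. We regard each blue free site as part of the wire, or of the component of $\Gamma\setminus Z$, to which it is attached. Put
\[
m=\lfloor L^{\alpha/2}/2\rfloor,\qquad s=r^{1/4},\qquad\theta=w_0/50,\qquad\delta=\rho^m,
\]
with $\rho$ as in Lemma \ref{contract}. If $C_1$ is large, then $\delta\le e^{-\sqrt m}$ and $\theta\ge1/r$.

\smallskip
\emph{Step 1: Moving the energy.} Consider all pieces $U$ of our wires as in \eqref{transfer}, for all colors of their free sites. The determinants $\det(H_U-E)$ and the cofactors giving $R_{uv}$ form a family of at most $e^r$ nonzero integer polynomials, each of degree at most $L^2\le r$.

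Such a polynomial has modulus at least $e^{-r^7}$ at distance at least $e^{-r^6}$ from its roots. Comparing Lebesgue measures, we see that every point of $I$ is within $e^{-r^5}$ of a transcendental $E\in I$ at which all these lower bounds hold. At this $E$, Cramer's rule gives
\begin{equation}\label{norm}
\|g_U\|\le e^{r^8}\quad\text{for all these pieces and colors.}
\end{equation}
By the Lipschitz bound in Lemma \ref{qreg}, it suffices to fix such an $E$ and to show that $q_{x,r}(E)\le\frac12e^{-\sqrt r}$ with the required probability.

\smallskip
\emph{Step 2: Choosing the cuts.} In each wire, take $m(2m+1)$ of the switches in (W3), in their natural order. Divide them into $m$ consecutive blocks of $2m+1$ switches.

For a given block, let $e$ be the central edge of its middle switch. Let $e^-$ be the edge just before its first central edge, and $e^+$ the edge just after its last one. Orient $e^-$ and $e^+$ toward $e$, and transport the vector $(1,0)$ from each of them to $e$. This gives two lines $\mathcal L^-,\mathcal L^+$ in the plane of possible values at the endpoints $u,u'$ of $e$, where $u$ is on the side of $e^-$. Call the block \emph{transverse} if $\angle(\mathcal L^-,\mathcal L^+)\ge\theta$.

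We claim that a block is transverse with probability at least $1/4$. Fix all bits except the two bits $\xi,\xi'$ of the middle switch. For some fixed $t,t'\in\mathbb R\cup\{\infty\}$, the two lines are
\[
\mathcal L^-:\ \psi(u')/\psi(u)=t+\xi w,\qquad\mathcal L^+:\ \psi(u)/\psi(u')=t'+\xi'w .
\]
Suppose that none of the four choices is transverse. Then the two possible lines $\mathcal L^-$ are within $2\theta$ of each other. Either $t=\infty$, or
\[
\frac{|w|}{\sqrt{(1+t^2)(1+(t+w)^2)}}<2\theta .
\]
In both cases one of them is within $\sqrt{2\theta/w_0}=1/5$ of the axis $\{\psi(u)=0\}$. Likewise, one choice of $\mathcal L^+$ is within $1/5$ of the other axis. These two lines are at distance at least $3/5$, a contradiction.

Different blocks use disjoint sets of bits. So, except with probability $Cr^2(3/4)^m$, every wire has a transverse block. The \emph{cut} of a wire is the edge $e$ of its first transverse block, or of its first block if none is transverse. It depends only on the bits in that wire.

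The components of $G$ after deleting the cuts are called \emph{cells}. By Lemma \ref{maximal}, a cell meeting $B(x,r)$ consists of one component of $\Gamma\setminus Z$ and parts of adjacent wires. As $x$ is $r$-sparse, such a cell has at most $CL^4\le s$ sites. The \emph{ports} of a cell are the oriented cuts that start in it; there are at most $6s$ of them. Both orientations of a cut may be ports of the same cell.

\smallskip
\emph{Step 3: Reflection at a port.} A \emph{local solution} on a cell assigns a value to each of its sites, and a separate value to the far end of each port, so that $H\varphi=E\varphi$ at its sites. Any two local solutions satisfy Green's identity
\begin{equation}\label{green}
\sum_{f\text{ port}}\det(\varphi_f,\chi_f)=0 .
\end{equation}

Fix a wire and one of its blocks. For now, cut this wire at the middle edge $e$ of that block, whatever its bits are, and cut the other wires by the rule of Step 2. Let $\mathcal C$ be the cell on the side of $e^-$, and assume that it meets $B(x,r)$. Let $U\subset\mathcal C$ be the piece between $e^-$ and $e$. Condition on all bits outside $U$. This fixes $\mathcal C\setminus U$, which we treat as a cell whose ports are $e^-$ and the ports $f\ne e$ of $\mathcal C$.

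Counting equations gives a nonzero complex local solution $\varphi$ on $\mathcal C\setminus U$ with
\[
\varphi_f\in\mathbb C\cdot(i,1)\quad\text{for all ports }f\ne e^- .
\]
At these ports $\det(\varphi_f,\bar\varphi_f)=i\|\varphi_f\|^2$. If $\varphi_{e^-}=0$, then \eqref{green} with $\chi=\bar\varphi$ shows that $\varphi$ vanishes at every port. The transcendental number $E$ would then be an eigenvalue of an integer matrix. Hence $\varphi_{e^-}\ne0$. This vector is independent of the bits in $U$.

Extend $\varphi$ through $U$, and write $\varphi_e=g_U\varphi_{e^-}=z_1+iz_2$ with $z_1,z_2\in\mathbb R^2$. By \eqref{green},
\begin{equation}\label{flux}
\sum_{f\ne e}\|\varphi_f\|^2=2|\det(z_1,z_2)|,
\end{equation}
where $f$ runs over the ports of $\mathcal C$. Condition also on all bits in $U$ except those of the first $m$ switches of the block. By \eqref{switch} and \eqref{norm}, Lemma \ref{contract} applies to $g_U$. So, except with probability $Cr^8\sqrt\delta$, the line $\mathcal L^-$ and the nonzero vectors among $z_1,z_2$ are pairwise within $\delta$ in the metric $\angle$.

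On this event, let $z$ be the longer of $z_1,z_2$. Let $\psi$ be any real local solution on $\mathcal C$, and let $M$ be the maximum of $\|\psi_f\|$ over the ports. By \eqref{green}, \eqref{flux} and the Cauchy--Schwarz inequality,
\[
|\det(\psi_e,z)|\le|\det(\psi_e,\varphi_e)|\le\sqrt{6s}\,M\sqrt{2\delta}\,\|z\| .
\]
It follows that
\begin{equation}\label{near}
\dist(\psi_e,\mathcal L^-)\le\sqrt{12s\delta}\,M+\delta M\le5\sqrt{s\delta}\,M .
\end{equation}
The same argument applies on the side of $e^+$. We take a union bound over all wires, all blocks and both sides, which covers in particular the cuts actually chosen. Together with Step 2, the probability of failure is at most $Cr^{11}(\sqrt\delta+(3/4)^m)\le\exp(-r^{c_1})$.

\smallskip
\emph{Step 4: The maximum principle.} Assume that no failure occurs, and let $\psi$ be a reduced solution in $B(x,r)$ with $\|\psi\|=1$. Let $e$ be a cut whose adjacent cells lie in $B(x,r-1)$, and let $M$ be the maximum of $\|\psi_f\|$ over their ports. Transversality and \eqref{near} give
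\[
\theta\|\psi_e\|\le\dist(\psi_e,\mathcal L^-)+\dist(\psi_e,\mathcal L^+)\le10\sqrt{s\delta}\,M .
\]
Hence $\|\psi_e\|\le M/2$. Ports of the same cell are within chemical distance $s+2$ of each other. Starting from the cell $\mathcal C$ of $x$, we can therefore iterate this inequality $\lfloor r/(4s)\rfloor$ times. So $\|\psi_f\|\le2^{-\lfloor r/(4s)\rfloor}$ at every port of $\mathcal C$.

The function $\psi1_{\mathcal C}$ is orthogonal to $\mathcal M(\mathcal C)$, and $(H-E)(\psi1_{\mathcal C})$ involves only the values at the ports. Lemma \ref{kalman} gives
\[
|\psi(x)|\le e^{Cs^2}\cdot12s\cdot2^{-\lfloor r/(4s)\rfloor}\le\exp\big(Cr^{1/2}-cr^{3/4}\big)\le\tfrac12e^{-\sqrt r}.\qedhere
\]
\end{proof}

\subsection{Exponential decay}

We now use a simple form of the multiscale analysis of \cite{FS,DK}. Let $n_0=\lceil E_0^{-C_2}\rceil$, where $C_2\ge C_1$ is a large absolute constant. We define rates $\mu_n$ and \emph{$n$-regular} sites by induction on $n$.

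For $n_0\le n<n_0^{10}$, put $\mu_n=n_0^{-6}$, and call a site $n$-regular if it is $n$-sparse. For $n\ge n_0^{10}$, put
\[
n'=\lfloor n^{1/10}\rfloor,\qquad r=\lfloor n^{1/2}\rfloor,\qquad\mu_n=(1-4n^{-1/5})\mu_{n'} .
\]
Call $x$ $n$-regular if every site of $D_n(x)$ is $r$-sparse, and at most $(n')^3$ of these sites fail to be $n'$-regular.

By induction, regularity depends only on the skeleton in $D_{3n}(x)$. Also $n_0^{-6}/2\le\mu_n\le n_0^{-6}$ for all $n$, since $n_0$ is large. We say that $x\in\Gamma^+$ is \emph{$n$-bad at $E$} if $q_{x,n}(E)\ge e^{-\mu_nn}/(3n)$.

\begin{proposition}\label{msa}
There is an absolute constant $c_2>0$ such that, for all $n\ge n_0$ and all sites $x$,
\[
P[x\text{ is not $n$-regular}]\le\exp(-n^{c_2}).
\]
Furthermore, if $x\in\Gamma^+$ is $n$-regular, then
\[
\sup_{E\in I}P^\Gamma[x\text{ is $n$-bad at }E]\le\exp(-n^{c_2}).
\]
\end{proposition}

\begin{proof}
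Take $c_2=\min\{c_1,1/30\}/3$. For $n<n_0^{10}$ we have $\mu_nn\le n^{2/5}$, so the claims follow from Propositions \ref{sparse} and \ref{first}. Let $n\ge n_0^{10}$, and assume the claims for $n'$.

Any set of more than $(n')^3$ sites contains $\lceil cn'\rceil$ sites at mutual distance more than $7n'$. Their $n'$-regularity events are independent. Hence
\begin{equation}\label{rec}
P[x\text{ is not $n$-regular}]\le9n^2\exp(-r^{3c_2})+\big(9n^2\exp(-(n')^{c_2})\big)^{cn'}\le\exp(-n^{c_2}).
\end{equation}

Now fix $E\in I$ and a skeleton for which $x$ is $n$-regular. Under $P^\Gamma$, the events of being $n'$-bad are independent for sites at mutual distance more than $7n'$. We apply the computation in \eqref{rec} to the $n'$-regular sites, using Proposition \ref{first} for the first term. With probability at least $1-\exp(-n^{c_2})$, we obtain:
\begin{itemize}
\item[(a)] $q_{y,r}(E)\le e^{-\sqrt r}$ for all $y\in B(x,n)$;
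\item[(b)] at most $2(n')^3$ sites of $B(x,n)$ are $n'$-bad at $E$.
\end{itemize}
We show that (a) and (b) prevent $x$ from being $n$-bad.

Let $\psi$ be a reduced solution in $B(x,n)$ with $\psi(x)\ne0$. Starting at $y=x$, we make the following moves as long as $d(x,y)\le n-r$. If $y$ is not $n'$-bad, we move to a site of $B(y,n')$ where $|\psi|$ is larger by a factor of at least $e^{\mu_{n'}n'}$. Such a site exists because the ball has at most $(3n')^2$ sites. If $y$ is $n'$-bad, we use (a) to move to a site of $B(y,r)$ where $|\psi|$ is at least twice as large.

Since $|\psi|$ increases strictly, no site is visited twice, and the procedure stops. By (b), moves of the second kind cover a chemical distance of at most $2(n')^3r\le2n^{4/5}$. So there are at least $(n-3n^{4/5})/n'$ moves of the first kind. This gives
\[
q_{x,n}(E)\le e^{-\mu_{n'}(n-3n^{4/5})}=e^{-\mu_nn}e^{-\mu_{n'}n^{4/5}}<\frac{e^{-\mu_nn}}{3n},
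\]
where we used $\mu_{n'}n^{4/5}\ge n^{1/5}/2$.
\end{proof}

\subsection{From one energy to all energies}

For $x\in\Gamma^+$, let $\mathcal E_{x,n}$ be the set of $E\in I$ at which $x$ is $n$-bad. For any site $x$, let $F(x,n)$ be the event that at least one of the following holds:
\begin{itemize}
\item some site of $D_{3n}(x)$ is not $n$-regular;
\item $x\in\Gamma^+$, and $\mathcal E_{x,n}\cap\mathcal E_{y,n}\ne\emptyset$ for some $y\in B(x,3n)\setminus B(x,2n)$.
\end{itemize}
This event is determined by $D_{7n}(x)$. Counting intervals of bad energies is a known way to pass from fixed to variable energy; see \cite{Ch}. The version below needs no regularity of the disorder.

\begin{lemma}\label{two}
For $n\ge n_0$, we have $P[F(x,n)]\le Cn^4\exp(-n^{c_2})$. Outside $F(x,n)$, if $x$ and $y$ are blue and $2n<d(x,y)\le3n$, then
\[
Q(x,y)\le6n\,e^{-\mu_nn}.
\]
\end{lemma}

\begin{proof}
Fix $\Gamma$, and two $n$-regular sites $x,y\in\Gamma^+$ with $y\notin B(x,2n)$. The balls $B(x,n)$ and $B(y,n)$ are disjoint, so $\mathcal E_{x,n}$ and $\mathcal E_{y,n}$ are independent under $P^\Gamma$. By Lemma \ref{qreg}, each is a union of at most $Cn^2$ closed intervals. If they intersect, then an endpoint of an interval of one set belongs to the other set. Conditioning on each set in turn and using Proposition \ref{msa}, we bound the probability of this by $Cn^2\exp(-n^{c_2})$. Summing over $y$, and adding the probability of an irregular site, proves the first claim.

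For the second claim, let $\Pi$ be the projection onto the orthogonal complement of
\[
\mathcal M(B(x,n-1))\oplus\mathcal M(B(y,n-1)).
\]
The two summands are orthogonal and $H$-invariant. The first contains $(1-\Pi)\delta_x$, and the second contains $(1-\Pi)\delta_y$. Hence
\[
\langle\delta_x,f(H)\delta_y\rangle=\langle\Pi\delta_x,f(H)\Pi\delta_y\rangle .
\]
For blue $u,v\in B(x,n)\cup B(y,n)$, consider the spectral measures $\tau_{uv}(\cdot)=\langle\Pi\delta_u,1_{(\cdot)}(H)\Pi\delta_v\rangle$. Their trace $\tau=\sum_u\tau_{uu}$ has mass at most $18n^2$. The matrix $\Phi(E)=(d\tau_{uv}/d\tau)(E)$ is real, symmetric and positive semidefinite with trace $1$. So its columns have norm at most $1$.

For $u\in B(x,n-1)$ we have $\sum_{u'}H_{uu'}\tau_{u'v}(dE)=E\,\tau_{uv}(dE)$. For $\chi\in\mathcal M(B(x,n-1))$ we have $\sum_u\chi(u)\tau_{uv}=0$. Thus, for $\tau$-almost every $E$, each column of $\Phi(E)$ restricts to a reduced solution in $B(x,n)$. The same holds in $B(y,n)$. By symmetry of $\Phi$,
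\[
|\Phi_{xy}(E)|\le\min\{q_{x,n}(E),q_{y,n}(E)\}.
\]
Outside $F(x,n)$, the right side is less than $e^{-\mu_nn}/(3n)$ for all $E\in I$. Since $Q(x,y)=\int_I|\Phi_{xy}|\,d\tau$, the claim follows.
\end{proof}

\subsection{Proofs of Theorem \ref{t1} and Corollaries \ref{c1} and \ref{c2}}

\begin{proof}[Proof of Theorem \ref{t1}]
By \eqref{dom} and Lemma \ref{two},
\[
\nu_k[F(x,n)]\le C(|x|+n)^C\exp(-n^{c_2}).
\]
This is summable over all pairs $(x,n)$ with $n\ge\max\{n_0,\log^{2/c_2}(3+|x|)\}$. By the Borel--Cantelli lemma, almost surely only finitely many of these events occur.

Apply Lemma \ref{two} with $n=\lceil d(x,y)/3\rceil$. For some random $n_1<\infty$, we get
\[
Q(x,y)\le6n\exp(-n_0^{-6}n/2)\quad\text{whenever }n\ge\max\{n_1,\log^{2/c_2}(3+|x|)\}.
\]
For the other pairs we use $Q\le1$. Since $n_0=\lceil E_0^{-C_2}\rceil$, the upper bound in \eqref{main} follows with a large absolute constant $C_0$.

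For the lower bound, put $j=d(x,y)\ge1$. Up to sign, $\langle\delta_x,H^j\delta_y\rangle$ is the number of geodesics from $x$ to $y$, so its modulus is at least $1$. Energies in $I$ contribute at most $12^jQ(x,y)$ to it. The rest of the spectrum lies in $[0,1/2]$ and contributes at most $1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Apply Theorem \ref{t1}, for all $E_0=2^{-j}$ simultaneously if $b=1$. Chemical balls grow at most quadratically, so $\sum_yQ(x,y)^2<\infty$ for every $x$.

Let $\phi$ be the projection of $1_I(H)\delta_x$ onto the continuous subspace of $H$. For every $t$,
\[
\|\phi\|^2=\sum_y|\langle\delta_y,e^{-itH}\phi\rangle|^2 .
\]
The term indexed by $y$ is at most $Q(x,y)^2$, and its time average tends to $0$ by Wiener's theorem. By dominated convergence, $\phi=0$. Our windows cover the spectrum, except for the point $0$ when $b=1$. So the spectrum is pure point. Moreover, $0$ is not an eigenvalue of the Laplacian of an infinite connected graph.

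The eigenspace of $E\in I$ is spanned by the vectors $1_{\{E\}}(H)\delta_u$, which are bounded pointwise by $Q(u,\cdot)$. The Gram--Schmidt process uses only finite linear combinations, so it gives an orthonormal basis with the same rate of decay. For $b=1$, we obtain the stated rate by choosing a dyadic $E_0\le1/2$ with $\min\{E,1\}/2\le E_0\le E$.

When $b=0$, we have $|\langle\delta_y,e^{-itH}\delta_x\rangle|\le Q(x,y)$ for all $t$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Let $d_n=\min\{d(0,y):|y|\ge n\}$. The correlator $Q(0,\cdot)$ vanishes outside the cluster of the origin, so Theorem \ref{t1} gives
\[
\tfrac12\,12^{-d_n}\le\sup_{|y|\ge n}Q(0,y)\le CK\exp(-E_0^{C_0}d_n).
\]
The first claim now follows from \eqref{chem}. The second follows from \eqref{chem} and Corollary \ref{c1}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} M. Aizenman and A. Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math. J.} 99 (1999).
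\bibitem{AG} M. Aizenman and G. Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, \emph{J. Stat. Phys.} 63 (1991).
\bibitem{AO} S. Alexander and R. Orbach, Density of states on fractals: ``fractons'', \emph{J. Physique Lett.} 43 (1982).
\bibitem{BO} S. Becker and I. Oltman, Quantum percolation conjecture on regular trees, arXiv:2609.38017.
\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli, Anderson localization for Bernoulli and other singular potentials, \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{CCFST} J. T. Chayes, L. Chayes, J. R. Franz, J. P. Sethna and S. A. Trugman, On the density of states for the quantum percolation problem, \emph{J. Phys. A} 19 (1986).
\bibitem{Ch} V. Chulaevsky, From fixed-energy localization analysis to dynamical localization: an elementary path, \emph{J. Stat. Phys.} 154 (2014).
\bibitem{DHS} M. Damron, J. Hanson and P. Sosoe, Strict inequality for the chemical distance exponent in two-dimensional critical percolation, \emph{Comm. Pure Appl. Math.} 74 (2021).
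\bibitem{DS} M. Damron and A. Sapozhnikov, Outlets of 2D invasion percolation and multiple-armed incipient infinite clusters, \emph{Probab. Theory Related Fields} 150 (2011).
\bibitem{DMMY} I. \DJ ankovi\'c, M. Markering, J. Miller and Y. Yuan, The scaling limit of random walk and the intrinsic metric on planar critical percolation, arXiv:2604.14122.
\bibitem{DiS} J. Ding and C. Smart, Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice, \emph{Invent. Math.} 219 (2020).
\bibitem{DK} H. von Dreifus and A. Klein, A new proof of localization in the Anderson tight binding model, \emph{Comm. Math. Phys.} 124 (1989).
\bibitem{FS} J. Fr\"ohlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, \emph{Comm. Math. Phys.} 88 (1983).
\bibitem{Go} I. Goldsheid, Exponential growth of products of non-stationary Markov-dependent matrices, \emph{Int. Math. Res. Not.} (2022).
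\bibitem{GK} A. Gorodetski and V. Kleptsyn, Non-stationary Anderson localization, arXiv:2403.15970.
\bibitem{HA} A. B. Harris and A. Aharony, Anomalous diffusion, superlocalization and hopping conductivity on fractal media, \emph{Europhys. Lett.} 4 (1987).
\bibitem{K1} H. Kesten, The incipient infinite cluster in two-dimensional percolation, \emph{Probab. Theory Related Fields} 73 (1986).
\bibitem{K2} H. Kesten, Subdiffusive behavior of random walk on a random cluster, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 22 (1986).
\bibitem{LS} Y.-E. L\'evy and B. Souillard, Superlocalization of electrons and waves in fractal media, \emph{Europhys. Lett.} 4 (1987).
\bibitem{LLZ} L. Li, S. Liu and L. Zhang, Localization near the edge for the lattice Anderson--Bernoulli model on general dimension, arXiv:2609.30209.
\bibitem{Lu} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues, \emph{Geom. Funct. Anal.} 4 (1994).
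\bibitem{NYO} T. Nakayama, K. Yakubo and R. Orbach, Dynamical properties of fractal networks: scaling, numerical simulations, and physical realizations, \emph{Rev. Mod. Phys.} 66 (1994).
\bibitem{N} P. Nolin, Near-critical percolation in two dimensions, \emph{Electron. J. Probab.} 13 (2008).
\bibitem{O} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026).
\bibitem{RT} R. Rammal and G. Toulouse, Random walks on fractal structures and percolation clusters, \emph{J. Physique Lett.} 44 (1983).
\bibitem{SVW} C. Shubin, R. Vakilian and T. Wolff, Some harmonic analysis questions suggested by Anderson--Bernoulli models, \emph{Geom. Funct. Anal.} 8 (1998).
\bibitem{SW} S. Smirnov and W. Werner, Critical exponents for two-dimensional percolation, \emph{Math. Res. Lett.} 8 (2001).
\bibitem{Y} C.-L. Yao, Multi-arm incipient infinite clusters in 2D: scaling limits and winding numbers, arXiv:1510.02540.
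\end{thebibliography}

\end{document}
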